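\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\lsim}{\preccurlyeq}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\z}{\mathbf{z}}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[The sixth moment of an individual $L$-function]{The sixth moment of an individual modular form $L$-function in the weight aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every Hecke cusp form $f$ of level one and weight $2K$, we show that the integral of $|L_f(1/2+it)|^6$ over $|t|\le K^{3/8}$ is $O(K^{2+\epsilon})$. This is the size that the Weyl bound allows for a single value. We also show that the mean square over $|t|\le\tau$ is $O(K^{\epsilon}(K/\tau)^{2/3})$ in this range. Thus the Weyl bound is beaten for each individual form after averaging over a segment whose length is an arbitrarily small power of $K$. Both results hold for Maass forms of spectral parameter $K$ in the range $|t|\le K^{1/4}$. The proof uses the shifts in the fourth moment as an amplifier.
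\end{abstract}

\maketitle

\section{Introduction}

Let $H_{2k}$ be the set of normalized Hecke cusp forms of level one and weight $2k$, and let
\begin{equation}\label{M4}
\mathcal{M}_4(\alpha_1,\alpha_2,\alpha_3,\alpha_4)=\sum_{f\in H_{2k}}\omega_f\prod_{i=1}^4L_f(1/2+\alpha_i)
\end{equation}
be the harmonically weighted fourth moment with shifts. Extending work of Kuznetsov, Balkanova and Frolenkov \cite{BF} expressed \eqref{M4}, for small shifts, as the conjectured main term plus dual moments. With zero shifts and an average over $k^{1/3+\epsilon}$ weights, their formula yields Peng's estimate \cite{Peng} for $L_f(1/2)$. That estimate is the central case of the Weyl bound
\begin{equation}\label{Weyl}
L_f(1/2+it)\ll(K+|t|)^{1/3+\epsilon}
\end{equation}
of Jutila and Motohashi \cite[(1.1), (1.2)]{JM}; see also \cite{Iv,Ju01}. Here and in the statements below, $f$ is either a form in $H_{2K}$ or a Hecke--Maass cusp form of level one with spectral parameter $K$. We put $\theta=3/8$ in the first case and $\theta=1/4$ in the second.

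Lowering the exponent $1/3$ in the $K$-aspect is a well-known open problem. Our main result uses the shifts in \eqref{M4} to lower it for every $f$, on average over any sufficiently large set of small $t$.

\begin{thm}\label{thm:main}
Let $1\le\tau\le K^{\theta}$. For every $f$ and every measurable set $E\subset[-\tau,\tau]$,
\begin{equation}\label{main}
\int_E|L_f(1/2+it)|^2dt\ll_\epsilon K^{2/3+\epsilon}\min\left((1+|E|)^{2/3},\ \tau^{1/3}\right).
\end{equation}
\end{thm}

The two terms in the minimum give the following two consequences.

\begin{cor}\label{cor:six}
For every $f$,
\begin{equation}\label{six}
\int_{|t|\le K^{\theta}}|L_f(1/2+it)|^6dt\ll_\epsilon K^{2+\epsilon}.
\end{equation}
In particular, for $\delta>0$ the inequality $|L_f(1/2+it)|\le K^{1/3-\delta}$ holds for all $|t|\le K^\theta$ outside a set of measure $O(K^{6\delta+\epsilon})$.
\end{cor}

\begin{cor}\label{cor:two}
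For every $f$ and $1\le\tau\le K^\theta$,
\begin{equation}\label{two}
\frac1\tau\int_{-\tau}^{\tau}|L_f(1/2+it)|^2dt\ll_\epsilon K^{\epsilon}(K/\tau)^{2/3}.
\end{equation}
\end{cor}

\begin{rem}
These results fall short of a sub-Weyl bound at a prescribed point such as $t=0$. That problem remains open, and any reduction of the exponent $2$ in \eqref{six} would solve it.
\end{rem}

The closest earlier result is the geodesic restriction theorem of Blomer, Khan and Young \cite[Theorem 1.7]{BKY}. By the Parseval identity given there, it implies that
\begin{equation}\label{BKY}
\int_{|t|\le\sqrt K}|L_f(1/2+it)|^2dt\ll K^{3/4+\epsilon},\qquad f\in H_{2K}.
\end{equation}
Together with \eqref{Weyl}, this gives the exponent $25/12$ in \eqref{six}, and it improves on the Weyl bound in mean square once $\tau>K^{1/12+\epsilon}$. Estimate \eqref{two} is stronger than both \eqref{Weyl} and \eqref{BKY} for $K^\epsilon<\tau<K^{1/4-\epsilon}$. We use \eqref{BKY} only to pass from $\theta=1/4$ to $\theta=3/8$ in the holomorphic case.

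The bound \eqref{six} is a counterpart in the weight aspect of Heath-Brown's twelfth moment of the zeta function \cite{HB} and of Jutila's sixth moment for a fixed cusp form \cite{Ju87}. It also complements the twelfth moments of central values due to Jutila \cite{Ju04} and to Humphries and Khan \cite{HK}. Those limit the number of forms that are large at one point, whereas \eqref{six} limits the set of points at which one form is large.

We now describe the proof. By duality, as in the Hal\'asz--Montgomery method, the left side of \eqref{main} is the square of
\[
P_f=\int_E\eta(t)L_f(1/2+it)\,dt
\]
for some $\eta$ with $\|\eta\|_2=1$. We keep $\eta$ fixed and sum $\omega_f|P_f|^4$ over all forms with $|k-K|\le G$. In effect this integrates \eqref{M4} against four copies of $\eta$. Once the first $K^{2/3}$ terms of the Dirichlet series are removed, the main terms contribute $GK^\epsilon$, regardless of the size of $E$. The dual moments are $O(K^\epsilon(K/G)^{1/2})$ for each choice of shifts, so their total is at most $|E|^2$ times this. Balancing the two contributions gives the first bound in \eqref{main}.

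The second bound needs cancellation between different shifts. Reciprocity replaces $t_i$ by $\frac12(t_1+t_2+t_3+t_4)-t_i$, a substitution that is visible, up to signs, in \cite[Theorem 1.1]{BF}. If $t_1+t_2$ and $t_3+t_4$ are fixed, two of the new shifts depend only on $t_1-t_2$ and the other two only on $t_3-t_4$. The spectral large sieve then gives square root cancellation in both differences, and the factor $|E|^2$ becomes $\tau$.

We need large shifts, which \cite{BF} does not cover, so we derive a smoothed reciprocity formula directly. The method is the double Voronoi summation of Kuznetsov \cite{Ku}, completed by Motohashi \cite{Mo03}. As usual in this method, a root number is inserted in the moment. We produce it by applying the functional equation to one of the four factors.

\section{Notation and preliminaries}

Fix a small $\epsilon>0$ and let $K$ be large. We write $X\lsim Z$ if $|X|\ll K^{C\epsilon}Z$ for an absolute constant $C$. A quantity is \emph{negligible} if it is $O_B(K^{-B})$ for every $B$. We put $e(x)=e^{2\pi ix}$. Until the end of Section \ref{sec:dual}, the parameters satisfy
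\begin{equation}\label{param}
1\le\tau\le K^{2/5}\le T\le K^{2/3-\epsilon},\qquad G=K/T,\qquad K^{-1/3}\le Y\le K^{\epsilon}.
\end{equation}

It is convenient to regard the whole spectrum of level one as a measure space, with measure $df$. Each point $f$ has real Hecke eigenvalues $\lambda_f(n)\ll n$, a real parameter $r_f$ and a root number $\varepsilon_f$.
\begin{itemize}
\item A form $f\in H_{2k}$ has $r_f=k-1/2$, $\varepsilon_f=(-1)^k$ and mass $(2k-1)\omega_f/\pi^2$, where $\omega_f=\Gamma(2k-1)(4\pi)^{1-2k}\langle f,f\rangle^{-1}$.
\item An $L^2$-normalized Maass form $u_j$ has $r_f=t_j$, its parity as $\varepsilon_f$, and mass $|\rho_j(1)|^2/\cosh\pi t_j$, where $\rho_j(1)$ is its first Fourier coefficient.
\item The Eisenstein series with parameter $r\in\mathbb R$ has $\lambda_f(n)=\sum_{ab=n}(a/b)^{ir}$ and $\varepsilon_f=1$, and here $df=\pi^{-1}|\zeta(1+2ir)|^{-2}dr$.
\end{itemize}
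The set $\{f:||r_f|-K|\le2G\}$ has measure $\lsim GK$; see \cite[Theorem 3.3]{Mo97} for the Maass forms. By Deligne's bound and \cite{Iw}, a cusp form with $r_f\asymp K$ has mass $\gg K^{-\epsilon}$ and satisfies
\begin{equation}\label{RS}
\sum_{n\le N}\lambda_f(n)^2\ll(KN)^\epsilon N.
\end{equation}
The spectral large sieve \cite[Theorem 2]{DI} states that for $R,M\ge1$,
\begin{equation}\label{LS}
\int_{|r_f|\le R}\Bigl|\sum_{n\le M}a_n\lambda_f(n)\Bigr|^2df\ll M^\epsilon(R^2+M)\sum_{n\le M}|a_n|^2.
\end{equation}

For $m,n\ge1$ we use the Petersson formula
\begin{equation}\label{Pet}
\sum_{f\in H_{2k}}\omega_f\lambda_f(m)\lambda_f(n)=\delta_{m,n}+2\pi(-1)^k\sum_{c\ge1}\frac{S(m,n;c)}cJ_{2k-1}\Bigl(\frac{4\pi\sqrt{mn}}c\Bigr)
\end{equation}
and, for $\psi\in C_c^\infty(0,\infty)$, the Kuznetsov formula \cite[Theorems 2.3 and 2.5]{Mo97}
\begin{equation}\label{Kuz}
\sum_{c\ge1}\frac{S(m,\pm n;c)}c\,\psi\Bigl(\frac{4\pi\sqrt{mn}}c\Bigr)=\int\lambda_f(m)\lambda_f(n)\psi^\pm(f)\,df.
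\end{equation}
For $f\in H_{2k}$ one has $\psi^-(f)=0$ and $\psi^+(f)=\pi(-1)^k\int_0^\infty J_{2k-1}(x)\psi(x)\,dx/x$. For all other $f$, with $r=r_f$,
\begin{align*}
\psi^+(f)&=\frac{\pi i}{2\sinh\pi r}\int_0^\infty\bigl(J_{2ir}(x)-J_{-2ir}(x)\bigr)\psi(x)\frac{dx}x,\\
\psi^-(f)&=2\varepsilon_f\cosh(\pi r)\int_0^\infty K_{2ir}(x)\psi(x)\frac{dx}x.
\end{align*}

We work with two classes of weights. A \emph{window} is a smooth function $\phi$ supported in $|x-2K|\le4G$ with $\phi^{(j)}\ll_jG^{-j}$. Given $\Lambda\ge1$, a smooth function $A$ supported in $[Y/2,2Y]$ is \emph{$Y$-admissible} if $A(y)=\int_{\mathbb R}\alpha(t)y^{-it}dt$, where
\begin{equation}\label{adm}
\int|\alpha(t)|^2\Bigl(1+\frac{|t|}\tau\Bigr)^jdt\ll_j1,\qquad\int|\alpha(t)|\Bigl(1+\frac{|t|}\tau\Bigr)^jdt\ll_j\Lambda
\end{equation}
for all $j\ge0$. The first condition implies the second with $\Lambda=\tau^{1/2}$, so we may assume that $\Lambda\le\tau^{1/2}$. If $A$ is $Y$-admissible, then so are $\overline{A}$ and $\tau^{-1}yA'(y)$, while $A^*(y):=A(1/y)$ is $Y^{-1}$-admissible. Also $y^jA^{(j)}(y)\ll\Lambda\tau^j$.

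\begin{lem}\label{lem:sample}
Let $B(y)=\int\beta(t)y^{-it}dt$. For $X>0$ and $M\gg1$,
\[
\sum_{m\asymp M}\frac{|B((m/X)^{\pm1})|^2}m\ll\Bigl(1+\frac\tau M\Bigr)\int|\beta(t)|^2\Bigl(1+\frac{|t|}\tau\Bigr)^2dt.
\]
\end{lem}
\begin{proof}
Put $h(y)=B((y/X)^{\pm1})$. Sum the inequalities
\[
|h(m)|^2\le\int_m^{m+1}\bigl(|h|^2+2|hh'|\bigr)dy
\]
over $m$, and apply the Cauchy--Schwarz inequality and Plancherel's theorem for the measure $dy/y$.
\end{proof}

\section{Special functions}

The first lemma is a standard evaluation of Bessel averages, carried out to arbitrary precision.

\begin{lem}\label{lem:bessel}
For every $B$ there are finite linear combinations $\D_+$ and $\D_-$ of the operators $x^l(d/dx)^j$ with $j\ge3l\geq0$, depending only on $B$ and $\epsilon$, such that for every window $g$,
\begin{align}
\sum_kg(2k-1)J_{2k-1}(x)&=\D_+g(x)+O(K^{-B}),&&x>0,\label{Jsum}\\
\frac2\pi\cosh(\pi r)\int_0^\infty K_{2ir}(x)\D_-g(x)\,dx&=g(2|r|)+O\Bigl(\frac{K^{-B}}{(1+|r|)^{3}}\Bigr),&&r\in\mathbb R.\label{Ksum}
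\end{align}
\end{lem}
\begin{proof}
In this proof $\hat g(\xi)=\int g(x)e^{-ix\xi}dx$. Let $(\vartheta(\xi),w(\xi))$ be either $(\sin\xi,1)$ or $(\arsinh\xi,(1+\xi^2)^{-1/2})$, and put
\[
F(x)=\frac1{2\pi}\int\hat g(\xi)w(\xi)e^{ix\vartheta(\xi)}d\xi.
\]
We have $\hat g(\xi)=Ge^{-2iK\xi}g_1(G\xi)$ with $g_1$ in a bounded set of Schwartz functions. Hence we may restrict smoothly to $|\xi|\le K^{\epsilon/2}/G$.

If $|x|\ge4K$, each integration by parts saves $G/|x|\le1/T$, and $F(x)$ is negligible. If $|x|\le4K$, then $x(\vartheta(\xi)-\xi)\ll K^{-\epsilon}$, because $G\ge K^{1/3+\epsilon}$. We expand $w(\xi)e^{ix(\vartheta(\xi)-\xi)}$ in monomials $x^l\xi^j$ and use Fourier inversion. In both ranges this gives
\begin{equation}\label{Fexp}
F=g+\mathcal Rg+O(K^{-B}),
\end{equation}
where $\mathcal R$ is a finite combination of operators $x^l(d/dx)^j$ with $j\ge\max(3l,2)$.

For the first choice of $(\vartheta,w)$, Bessel's integral and Poisson summation give $F(x)=\sum_ng(n)J_n(x)$. The left side of \eqref{Jsum} is then $(F(x)-F(-x))/2$, which proves \eqref{Jsum}.

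For the second choice, the formula \cite[10.32.7]{HMF}
\[
\cosh(\pi r)K_{2ir}(x)=\int_0^\infty\cos(x\sinh u)\cos(2ru)\,du
\]
shows that $\frac2\pi\cosh(\pi r)\int K_{2ir}(x)g(x)dx=F(2r)+F(-2r)$. Integration by parts in $u=\arsinh\xi$ gives $F(x)\ll(K/|x|)^4$. Since $B$ is arbitrary, the error in \eqref{Fexp} may therefore be taken to be $O(K^{-B}(1+|x|)^{-3})$. Finally, $K^{3\epsilon}\mathcal Rg$ is again a window. So \eqref{Ksum} holds with $\D_-=\sum_{0\le n\le n_0}(-\mathcal R)^n$ for large $n_0$.
\end{proof}

From now on $\rho=\sigma+i\gamma$ and $\tilde\psi(\rho)=\int_0^\infty\psi(x)(x/2)^{2\rho}dx/x$.

\begin{lem}\label{lem:MB}
There are complex measures $\nu_f^\pm$, independent of $\psi$, such that $\psi^\pm(f)=\int\tilde\psi\,d\nu_f^\pm$. With $r=r_f$, each consists of at most the following parts:
\begin{enumerate}
\item a density $O((1+|\gamma-r|)^{-5/4}(1+|\gamma+r|)^{-5/4})$ on the line $\sigma=3/4$;
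\item if $|r|\ge1$, point masses $O(|r|^{-1/2})$ at $\rho=\pm ir$;
\item if $|r|<1$, a bounded density on the boundary of the rectangle $|\sigma|\le\epsilon$, $|\gamma|\le2$.
\end{enumerate}
\end{lem}
\begin{proof}
Mellin inversion and \cite[10.22.43, 10.43.19]{HMF} give
\[
\psi^\pm(f)=\frac1{2\pi i}\int_{(-1/8)}\tilde\psi(\rho)\Gamma_f^\pm(\rho)\,d\rho.
\]
For holomorphic $f$ one has $\Gamma_f^+(\rho)=\pi\varepsilon_f\Gamma(r-\rho)/\Gamma(r+1+\rho)$ with $r\ge11/2$. Otherwise
\begin{align*}
\Gamma_f^+(\rho)&=\cos(\pi\rho)\Gamma(ir-\rho)\Gamma(-ir-\rho),\\
\Gamma_f^-(\rho)&=\varepsilon_f\cosh(\pi r)\Gamma(ir-\rho)\Gamma(-ir-\rho).
\end{align*}
Move the contour to $\sigma=3/4$. The only possible poles are at $\pm ir$. Stirling's formula gives (1) and (2). For $|r|<1$ we write the sum of the residues as an integral over the boundary of the rectangle.
\end{proof}

\section{Reduction of the fourth moment to sums of Kloosterman sums}

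For an admissible $A$ and $|r_f|\asymp K$, define
\[
P_f(A)=\sum_{n\ge1}\frac{\lambda_f(n)}{\sqrt n}A\Bigl(\frac{2\pi n}{|r_f|}\Bigr).
\]
This section and the next two prove the following estimate.

\begin{thm}\label{thm:four}
Assume \eqref{param} and let $A$ be $Y$-admissible. Then
\[
\int_{||r_f|-K|\le G}|P_f(A)|^4df\lsim G(K+\mathcal E),
\]
where
\begin{equation}\label{Edef}
\mathcal E=\min\left(\Lambda^4(T^{3/2}+\tau^2),\ \tau T^{3/2}+\tau^3T^{1/2}+\tau^4\right).
\end{equation}
\end{thm}

We start by introducing the root number.

\begin{lem}\label{lem:reflect}
For $|r_f|\asymp K$ one has $P_f(A)=\varepsilon_fP_f(A^*)+O(1)$.
\end{lem}
\begin{proof}
By Mellin inversion,
\[
P_f(A)=\int\alpha(t)\Bigl(\frac{|r_f|}{2\pi}\Bigr)^{it}L_f(1/2+it)\,dt.
\]
For Eisenstein series there are also two residues. They involve $\alpha(\pm r_f-i/2)$ and are negligible, because $y^jA^{(j)}\ll\Lambda\tau^j$.

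The functional equation reads $L_f(1/2+it)=\varepsilon_fX_f(t)L_f(1/2-it)$, with $|X_f(t)|=1$ and $X_f(0)=1$. For $|t|\le K^{2/3}$, Stirling's formula gives
\[
\frac d{dt}\arg X_f(t)=-2\log\frac{|r_f|}{2\pi}+O\Bigl(\frac{1+t^2}{K^2}\Bigr).
\]
Hence $X_f(t)=(|r_f|/2\pi)^{-2it}+O((1+|t|)^3K^{-2})$, and this is trivially true for larger $|t|$. The first term produces $\varepsilon_fP_f(A^*)$. By the convexity bound, the second contributes $\lsim\Lambda\tau^3K^{-3/2}\le K^{-1/10}$.
\end{proof}

Let $A_1,A_2,A_3$ be $Y$-admissible, let $A_4$ be $Y^{-1}$-admissible, and let $\phi$ be a window. For $a,b\in\mathbb N$, $c>0$ and $\z\in(0,\infty)^4$, put $\Pi=\sqrt{z_1z_2z_3z_4}$ and
\begin{gather*}
V(\z)=A_1\Bigl(\frac{az_1}\Pi\Bigr)A_2\Bigl(\frac{az_2}\Pi\Bigr)A_3\Bigl(\frac{bz_3}\Pi\Bigr)A_4\Bigl(\frac{bz_4}\Pi\Bigr),\\
F_c(\z)=\Pi^{-1}\phi(4\pi c\Pi)V(\z).
\end{gather*}
If $y_1,\dots,y_4$ are the four arguments in $V$, then
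\begin{equation}\label{yz}
y_1y_2=\frac{a^2}{z_3z_4},\qquad\frac{y_1}{y_2}=\frac{z_1}{z_2},\qquad y_3y_4=\frac{b^2}{z_1z_2},\qquad\frac{y_3}{y_4}=\frac{z_3}{z_4}.
\end{equation}
Therefore $V$ is supported on
\begin{equation}\label{supp}
z_1\asymp z_2\asymp b,\qquad z_3\asymp a,\qquad z_4\asymp aY^{-2},
\end{equation}
and $F_c=0$ unless $abc\asymp KY$. Moreover $z_i^j\partial_{z_i}^jV\ll\Lambda^4\tau^j$. Define
\begin{equation}\label{Sigma}
\Sigma=\sum_{a,b\le K^2}\sum_{c\ge1}\frac1{abc^3}\sum_{\n\in\mathbb N^4}S(n_1n_2,\pm n_3n_4;c)F_c(\n/c).
\end{equation}

\begin{lem}\label{lem:reduce}
Theorem \ref{thm:four} holds if every sum \eqref{Sigma} is $\lsim G(1+\mathcal E/K)$.
\end{lem}
\begin{proof}
Take a window $\phi\ge0$ that equals $1$ on $|x-2K|\le2G$, and take $(A_1,A_2,A_3,A_4)=(A,A,\overline A,\overline{A^*})$. Lemma \ref{lem:reflect} gives
\[
|P_f(A)|^4=\varepsilon_f\prod_iP_f(A_i)+O(|P_f(A)|^3).
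\]
The error is at most $\frac12|P_f(A)|^4+O(1)$. So the moment in Theorem \ref{thm:four} is $\lsim GK+|\mathcal M|$, where
\[
\mathcal M=\int\varepsilon_f\phi(2|r_f|)\prod_iP_f(A_i)\,df.
\]
Applying the Hecke relation to the first two factors and to the last two, we obtain
\[
\mathcal M=\sum_{a,b,\n}\frac1{ab\sqrt{n_1n_2n_3n_4}}\int\varepsilon_f\lambda_f(n_1n_2)\lambda_f(n_3n_4)g(2|r_f|)\,df,
\]
where
\[
g(x)=\phi(x)A_1\Bigl(\frac{4\pi an_1}x\Bigr)A_2\Bigl(\frac{4\pi an_2}x\Bigr)A_3\Bigl(\frac{4\pi bn_3}x\Bigr)A_4\Bigl(\frac{4\pi bn_4}x\Bigr).
\]
All summation variables are at most $K^2$. Since $\tau/K\le1/G$, the function $\Lambda^{-4}g$ is a window.

For the holomorphic part we use \eqref{Pet}. The diagonal term is an alternating sum over $k$ and is negligible by Poisson summation. In the remaining terms the two signs $(-1)^k$ cancel. Moduli $c>K^{10}$ are negligible by the power series of $J_{2k-1}$. To the other moduli we apply \eqref{Jsum} with the function $xg(x)$.

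For the rest of the spectrum we use \eqref{Ksum}, and then \eqref{Kuz} with the minus sign and $\psi(x)=x\D_-g(x)/\pi$.

In both cases we arrive at sums of $c^{-1}S(n_1n_2,\pm n_3n_4;c)$ against $\D_+(xg)$ or $x\D_-g$, evaluated at $x=4\pi\sqrt{n_1n_2n_3n_4}/c$. Now $K^lG^{-j}\le1$ for $j\ge3l$, and $\tau^{-1}y\,d/dy$ preserves admissibility. By the Leibniz rule, each of the two functions is therefore $K$ times a sum of $O(1)$ functions of the same form as $g$. The new windows and admissible weights do not depend on $a$, $b$ or $\n$. Finally, for $\z=\n/c$ one has $\sqrt{n_1n_2n_3n_4}=c^2\Pi$, $x=4\pi c\Pi$ and $4\pi n_i/x=z_i/\Pi$. Up to a negligible error, $\mathcal M/K$ is thus a sum of $O(1)$ expressions \eqref{Sigma}.
\end{proof}

From here on $\widehat F(\m)=\int F(\z)e(-\m\cdot\z)d\z$. For $H\in C_c^\infty(\mathbb R^2)$ and $(h,c)=1$, Poisson summation modulo $c$ gives
\begin{equation}\label{Vor}
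\sum_{n_1,n_2}e\Bigl(\frac{hn_1n_2}c\Bigr)H\Bigl(\frac{n_1}c,\frac{n_2}c\Bigr)=c\sum_{m_1,m_2}e\Bigl(-\frac{\bar hm_1m_2}c\Bigr)\widehat H(m_1,m_2).
\end{equation}
We open the Kloosterman sum in \eqref{Sigma} and apply this twice:
\begin{equation}\label{dual}
\Sigma=\sum_{a,b\le K^2}\sum_{c\ge1}\frac1{abc}\sum_{\m\in\mathbb Z^4}S(m_1m_2,\pm m_3m_4;c)\widehat{F_c}(\m).
\end{equation}
Let $\Sigma^{(1)}$ consist of the terms with $m_1m_2=0$, and $\Sigma^{(2)}$ of those with $m_3m_4=0$. Let $\Sigma^{(0)}$ consist of the terms satisfying both conditions, and $\Sigma^{(3)}$ of those satisfying neither. Then
\begin{equation}\label{split}
\Sigma=\Sigma^{(1)}+\Sigma^{(2)}-\Sigma^{(0)}+\Sigma^{(3)}.
\end{equation}

\section{Analysis of $\Sigma^{(0)}$, $\Sigma^{(1)}$ and $\Sigma^{(2)}$}

These three sums contain the main terms of the fourth moment. It is essential that their estimate involves neither $\tau$ nor $\Lambda$.

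\begin{lem}\label{lem:zero}
For $i=0,1,2$ one has $\Sigma^{(i)}\lsim G$.
\end{lem}
\begin{proof}
By Poisson summation in one variable,
\begin{equation}\label{zerofreq}
\sum_{m_1m_2=0}\widehat H(m_1,m_2)=\sum_{z_2\in\mathbb Z}\int H\,dz_1+\sum_{z_1\in\mathbb Z}\int H\,dz_2-\iint H\,dz_1dz_2.
\end{equation}
About the supports of the $A_i$ we shall use only that they lie in $[K^{-1/3}/2,2K^{1/3}]$. The argument is then symmetric within each pair of variables and between the two pairs. So it suffices to treat $\Sigma^{(1)}$ and $\Sigma^{(0)}$, and the terms of \eqref{zerofreq} in which the first variable is integrated. The second variable is called $z$, and $\sum_z$ means either a sum or an integral.

By \eqref{supp}, all variables below can be restricted to $[K^{-1},K^3]$. For $K\ll X\ll K^{10}$ and $j\le5$ we have
\begin{equation}\label{L2}
\sum_{l_1,\dots,l_j}\frac{|A_i((l_1\cdots l_j/X)^{\pm1})|^2}{l_1\cdots l_j}\lsim1.
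\end{equation}
This follows from Lemma \ref{lem:sample} and the divisor bound, because $l_1\cdots l_j\gg K^{2/3}\ge\tau$ on the support. If one of the variables is continuous, \eqref{L2} follows from Plancherel's theorem instead.

In $\Sigma^{(1)}$ we undo \eqref{Vor} in $(m_3,m_4)$ and use $|S(0,n;c)|\le(n,c)$. It remains to bound
\[
\sum_{a,b,c}\frac1{abc^2}\sum_{n_3,n_4,z}(n_3n_4,c)\int|F_c(z_1,z,n_3/c,n_4/c)|\,dz_1.
\]
Replace $z_1$ by $X=c\Pi=\sqrt{z_1zn_3n_4}$. Then $\Pi^{-1}dz_1=2c\,dX/(zn_3n_4)$, and $X\asymp K$ runs over an interval of length $O(G)$. The last expression is therefore
\[
\ll G\sup_{X\asymp K}\sum_{a,b,c,z,n_3,n_4}\frac{(n_3n_4,c)}{abczn_3n_4}\Bigl|A_1\Bigl(\frac{acX}{zn_3n_4}\Bigr)A_2\Bigl(\frac{acz}X\Bigr)A_3\Bigl(\frac{bn_3}X\Bigr)A_4\Bigl(\frac{bn_4}X\Bigr)\Bigr|.
\]
Write $(n_3n_4,c)=g_3g_4$ with $n_3=g_3l_3$, $n_4=g_4l_4$ and $c=g_3g_4c'$. The sum is at most
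\[
\sum\frac{1}{abc'zg_3g_4l_3l_4}\Bigl|A_1\Bigl(\frac{ac'X}{zl_3l_4}\Bigr)A_2\Bigl(\frac{ac'zg_3g_4}X\Bigr)A_3\Bigl(\frac{bg_3l_3}X\Bigr)A_4\Bigl(\frac{bg_4l_4}X\Bigr)\Bigr|.
\]
Each of the eight variables occurs in exactly two of the four factors. We apply the Cauchy--Schwarz inequality in one variable at a time. This bounds the sum by the product of the $L^2$-norms of the four factors, each taken over its own variables with the logarithmic weights. Every norm is $\lsim1$ by \eqref{L2}. For $A_1$ we apply \eqref{L2} with $ac'X$ in place of $X$ and then sum over $a$ and $c'$. Hence $\Sigma^{(1)}\lsim G$.

In $\Sigma^{(0)}$ we use $S(0,0;c)\le c$ and apply \eqref{zerofreq} to both pairs, writing $z_2=z$ and $z_4=z'$. Replace $(z_1,z_3)$ by $X=c\Pi$ and $y=az_1/\Pi$. Then $\Pi^{-1}dz_1dz_3=2(czz')^{-1}dX\,dy/y$, and we obtain the bound
\[
G\sup_{X\asymp K}\sum_{a,b,c,z,z'}\frac{|A_2(acz/X)A_4(bcz'/X)|}{abczz'}\int_0^\infty\Bigl|A_1(y)A_3\Bigl(\frac{ab}{zz'y}\Bigr)\Bigr|\frac{dy}y.
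\]
The integral is $O(1)$ by the Cauchy--Schwarz inequality. The sum is $\lsim1$ by $|A_2A_4|\le|A_2|^2+|A_4|^2$ and \eqref{L2}.
\end{proof}

\section{Analysis of $\Sigma^{(3)}$}\label{sec:dual}

The remaining sum is the dual moment. Together with \eqref{split} and Lemmas \ref{lem:reduce} and \ref{lem:zero}, the next lemma proves Theorem \ref{thm:four}.

\begin{lem}\label{lem:dual}
One has $\Sigma^{(3)}\lsim\mathcal E/T=G\mathcal E/K$.
\end{lem}

We fix the signs $\delta_i=\pm1$ of the four frequencies in \eqref{dual} and write the frequencies as $\delta_im_i$ with $m_i\ge1$. The sum over $c$ is of the form \eqref{Kuz}, with
\[
\psi(x)=\widehat{F_c}(\delta_1m_1,\dots,\delta_4m_4),\qquad c=4\pi\sqrt{m_1m_2m_3m_4}/x.
\]
In the integral defining $\tilde\psi$, take $4\pi c\Pi$ as the new variable. This gives the factorization $\tilde\psi(\rho)=\Phi(\rho)I(\m,\rho)$, where
\begin{equation}\label{Phi}
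\Phi(\rho)=\int_0^\infty\phi(x)\Bigl(\frac{8\pi^2}x\Bigr)^{2\rho}\frac{dx}x\ll_B\frac{K^{-2\sigma}}T\Bigl(1+\frac{|\gamma|}T\Bigr)^{-B}
\end{equation}
and
\begin{equation}\label{I}
I(\m,\rho)=(m_1m_2m_3m_4)^\rho\int V(\z)\prod_{i=1}^4z_i^{\rho-1/2}e(-\delta_im_iz_i)\,d\z.
\end{equation}
By Lemma \ref{lem:MB}, our choice of signs contributes
\begin{equation}\label{spec}
\iint\Phi(\rho)Q_f(\rho)\,d\nu_f^\pm(\rho)\,df
\end{equation}
to $\Sigma^{(3)}$, where
\[
Q_f(\rho)=\sum_{a,b\le K^2}\frac1{ab}\sum_{\m\in\mathbb N^4}\lambda_f(m_1m_2)\lambda_f(m_3m_4)I(\m,\rho).
\]
Integration by parts in \eqref{I} shows that this series converges absolutely and is $O((K+|\gamma|)^{O(1)})$, uniformly in $f$. All interchanges leading to \eqref{spec} are therefore justified.

\begin{lem}\label{lem:Q}
Let $-\epsilon\le\sigma\le3/4$, $R\ge1$ and $1\le S\le K$. Then
\[
\int_{|r_f|\le R}\ \sup_{S\le1+|\gamma|\le2S}|Q_f(\sigma+i\gamma)|\,df\lsim(S+\tau)^{4\sigma}(R+S+\tau)^2\Delta(S)
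\]
with $\Delta(S)=\Lambda^4$. If $S\ge K^{2\epsilon}\tau$, this also holds with $\Delta(S)=\tau(1+\tau^2/S)$.
\end{lem}
\begin{proof}
Let $\alpha_i$ correspond to $A_i$ as in \eqref{adm}. We use the coordinates
\[
t_1=p+q,\qquad t_2=p-q,\qquad t_3=p'+q',\qquad t_4=p'-q'.
\]
By \eqref{yz}, one has $\prod_jy_j^{-it_j}=a^{-2ip}b^{-2ip'}\prod_jz_j^{iv_j}$, where
\begin{equation}\label{v}
v_1=p'-q,\qquad v_2=p'+q,\qquad v_3=p-q',\qquad v_4=p+q'.
\end{equation}
Put $\G_\delta(s)=(2\pi)^{-s}\Gamma(s)e^{-\pi i\delta s/2}$. Then
\begin{equation}\label{IMellin}
I(\m,\rho)=\int_{\mathbb R^4}a^{-2ip}b^{-2ip'}\prod_{j=1}^4\alpha_j(t_j)\frac{\G_{\delta_j}(1/2+\rho+iv_j)}{m_j^{1/2+iv_j}}\,d\mathbf t.
\end{equation}
To see this, insert a factor $e^{-\kappa(z_1+\dots+z_4)}$ in \eqref{I}, evaluate the four gamma integrals, and let $\kappa\to0^+$. Dominated convergence applies because the $\alpha_j$ decay rapidly. In our range, Stirling's formula gives $\G_\delta(s)\ll(1+|s|)^{\Re s-1/2}$.

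\emph{The first bound.} By \eqref{supp} we have $z_i\gg K^{-2\epsilon}$. Integration by parts in \eqref{I} lets us assume that all $m_i\le M=K^{3\epsilon}(S+\tau)$. By \eqref{adm}, we may then truncate each $\alpha_j$ in \eqref{IMellin} to $|t|\le K^\epsilon\tau$. The errors are negligible uniformly in $f$, and the set $|r_f|\le R$ has measure $O(R^2)$. Apart from these errors,
\[
\sup_\gamma|Q_f(\rho)|\lsim(S+\tau)^{4\sigma}\int\prod_j|\alpha_j(t_j)|\;|C_f(v_1,v_2)C_f(v_3,v_4)|\,d\mathbf t,
\]
where
\[
C_f(v,v')=\sum_{m,m'\le M}\frac{\lambda_f(mm')}{m^{1/2+iv}\,m'^{\,1/2+iv'}}.
\]
By \eqref{LS}, one has $\int_{|r_f|\le R}|C_f|^2df\lsim R^2+M^2$. The claim with $\Delta=\Lambda^4$ follows.

\emph{The second bound.} Let $S\ge K^{2\epsilon}\tau$. We fix the sign of $\gamma$ and restrict $a$ and $b$ to dyadic ranges $[a_0,2a_0)$ and $[b_0,2b_0)$. The phase in \eqref{I} has derivative $\gamma-2\pi\delta_im_iz_i$ with respect to $\log z_i$. Unless $m_iz_i\asymp S$, each integration by parts saves $\tau/(S+m_iz_i)$. So we may restrict to
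\begin{equation}\label{mrange}
m_1,m_2\asymp S/b_0,\qquad m_3\asymp S/a_0,\qquad m_4\asymp SY^2/a_0.
\end{equation}
These ranges can be chosen independently of $a$, $b$ and $\gamma$, and they are empty unless $a_0,b_0\ll S$.

We truncate the $\alpha_j$ as before, so that $|p|,|q|,|p'|,|q'|\le K^\epsilon\tau\le K^{-\epsilon}S$. The gamma factors in \eqref{IMellin} are then exponentially small unless every $\delta_j$ equals the sign $\delta$ of $\gamma$. Assume this, and put
\[
\Theta(s,q)=\frac{\G_\delta(s-iq)\G_\delta(s+iq)}{\G_\delta(s)^2}=\frac{\Gamma(s-iq)\Gamma(s+iq)}{\Gamma(s)^2}.
\]
For $|\Im s|\asymp S$, Stirling's formula and the estimate $(\log\Gamma)'''(s)\ll S^{-2}$ give
\begin{equation}\label{Theta}
\Theta(s,q)\ll1,\qquad\partial_s\Theta(s,q)\ll q^2/S^2\lsim\tau^2/S^2.
\end{equation}

By \eqref{v}, the integrals over $q$ and $q'$ separate. The part of $Q_f(\rho)$ under consideration is
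\begin{equation}\label{sep}
\ll S^{4\sigma}\iint_{|p|,|p'|\le K^\epsilon\tau}\bigl|Z_{b_0}(p')U_f(\gamma)\bigr|\,\bigl|Z_{a_0}(p)\widetilde U_f(\gamma)\bigr|\,dp\,dp'.
\end{equation}
Here $Z_{b_0}(p')=\sum_bb^{-1-2ip'}$, summed over the dyadic range, and
\begin{gather*}
U_f(\gamma)=\sum_{m_1,m_2}\frac{\lambda_f(m_1m_2)}{(m_1m_2)^{1/2+ip'}}B_\gamma\Bigl(\frac{m_2}{m_1}\Bigr),\\
B_\gamma(y)=\int\alpha_1(p+q)\alpha_2(p-q)\Theta(\tfrac12+\rho+ip',q)\,y^{-iq}dq.
\end{gather*}
The sum $\widetilde U_f$ is formed in the same way from $m_3,m_4,\alpha_3,\alpha_4$, with $p$ and $p'$ exchanged.

Let $\mathcal N(p)=\int|\alpha_1(p+q)\alpha_2(p-q)|^2dq$. For fixed $\gamma$, we apply \eqref{LS}, the divisor bound, and Lemma \ref{lem:sample} in the variable $m_1$:
\[
\int_{|r_f|\le R}|U_f(\gamma)|^2df\lsim(R+S)^2\Bigl(1+\frac{\tau b_0}S\Bigr)\mathcal N(p).
\]
By \eqref{Theta}, the same bound holds for $\partial_\gamma U_f$ with an additional factor $\tau^4/S^4$. On an interval of length $S$ one has $\sup|U|^2\le S^{-1}\int|U|^2+2\int|U\partial_\gamma U|$. Therefore
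\[
\int_{|r_f|\le R}\sup_\gamma|U_f(\gamma)|^2df\lsim(R+S)^2\Bigl(1+\frac{\tau^2}S\Bigr)\Bigl(1+\frac{\tau b_0}S\Bigr)\mathcal N(p).
\]
Next, $\int\mathcal N(p)dp\ll1$ by \eqref{adm}. The mean value theorem for Dirichlet polynomials gives $\int_{|p'|\le K^\epsilon\tau}|Z_{b_0}(p')|^2dp'\lsim1+\tau/b_0$. Since $b_0\ll S$ and $\tau\le S$,
\[
(1+\tau/b_0)(1+\tau b_0/S)\ll\tau.
\]
It follows that
\[
\iint|Z_{b_0}(p')|^2\int_{|r_f|\le R}\sup_\gamma|U_f(\gamma)|^2\,df\,dp\,dp'\lsim(R+S)^2\,\tau\Bigl(1+\frac{\tau^2}S\Bigr).
\]
The second factor in \eqref{sep} satisfies the same estimate. There Lemma \ref{lem:sample} is applied in $m_3$, and $m_3m_4\lsim S^2$ by \eqref{mrange}. The Cauchy--Schwarz inequality in \eqref{sep} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dual}]
Split \eqref{spec} into dyadic ranges $1+|r_f|\asymp R$ and $1+|\gamma|\asymp S$. By \eqref{Phi}, the ranges with $S>K^\epsilon T$ are negligible. Put
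\[
\mathcal E(S)=S^{-1/2}(S+\tau)^2\Delta(S).
\]
In parts (2) and (3) of Lemma \ref{lem:MB} we have $R\asymp S$ and $|\sigma|\le\epsilon$. By Lemma \ref{lem:Q}, these parts contribute $\lsim\mathcal E(S)/T$.

The density in part (1) has integral $O(S^{5/4}(R+S)^{-5/2})$ over the range of $\gamma$. After summation over $R$, this part contributes
\[
\lsim\frac{(S+\tau)^5\Delta(S)}{TK^{3/2}S^{5/4}}=\frac{\mathcal E(S)}T\Bigl(\frac{(S+\tau)^4}{SK^2}\Bigr)^{3/4}\ll\frac{\mathcal E(S)}T,
\]
because $S\le K^{2/3}$ and $\tau\le K^{1/2}$.

The choice $\Delta=\Lambda^4$ gives $\mathcal E(S)\lsim\Lambda^4(T^{3/2}+\tau^2)$ for all $S$. Since $\Lambda^4\le\tau^2$, it also gives $\mathcal E(S)\lsim\tau^4$ for $S<K^{2\epsilon}\tau$. For larger $S$, the other choice of $\Delta$ gives $\mathcal E(S)\lsim\tau T^{3/2}+\tau^3T^{1/2}$. These are the two bounds in \eqref{Edef}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

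Put $\varrho=\min((1+|E|)^2,\tau)$. We have to show that the integral in \eqref{main} is $\lsim K^{2/3}\varrho^{1/3}$. If $\varrho>K^{1/4}$, then $f$ is holomorphic and \eqref{BKY} suffices. So assume that $\varrho\le K^{1/4}$.

In the approximate functional equation \cite[Theorem 5.3]{IK}, insert a smooth dyadic partition of unity and move the Mellin integral of the weight function to real part $\epsilon$. For $|t|\le\tau$ this gives
\[
|L_f(1/2+it)|^2\lsim1+\sum_N\int_{|u|\le K^\epsilon}|D_N(t+u)|^2du,
\]
where
\[
D_N(t)=\sum_n\frac{\lambda_f(n)}{n^{1/2+it}}\,w\Bigl(\frac nN\Bigr).
\]
Here $w$ is a fixed smooth function supported in $[1/2,2]$, and $N\le K^{1+\epsilon/2}$ runs over powers of two. It is therefore enough to prove that
\[
\mathcal J:=\int_{E+u}|D_N(t)|^2dt\lsim K^{2/3}\varrho^{1/3}
\]
for each $N$ and $u$. If $N\le K^{2/3}$, the mean value theorem and \eqref{RS} give $\mathcal J\lsim\tau+N\ll K^{2/3}$.

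Now let $N>K^{2/3}$ and $\mathcal J>0$. Put $Y=2\pi N/r_f$ and
\[
\eta(t)=\mathcal J^{-1/2}\,\mathbf 1_{E+u}(t)\,\overline{D_N(t)}\Bigl(\frac{2\pi}{r_f}\Bigr)^{it},\qquad A(y)=w\Bigl(\frac yY\Bigr)\int\eta(t)y^{-it}dt.
\]
Then $P_f(A)=\mathcal J^{1/2}$, $\|\eta\|_2=1$ and $\|\eta\|_1\le|E|^{1/2}$. The function $\alpha$ attached to $A$ is the convolution of $\eta$ with a rapidly decreasing function. Hence $A$ is $Y$-admissible with $\Lambda=(1+|E|)^{1/2}$ and with $\tau+K^\epsilon$ in place of $\tau$.

We apply Theorem \ref{thm:four} with $T=K^{-\epsilon}(K/\varrho)^{2/3}$, which satisfies \eqref{param}. If $\varrho=(1+|E|)^2$, then
\[
\mathcal E\lsim\varrho T^{3/2}+\varrho\tau^2\ll K,
\]
because $\varrho\le K^{1/4}$ and $\tau\le K^{3/8}$. If $\varrho=\tau$, then $\tau\le K^{1/4}$ and
\[
\mathcal E\lsim K+K^{1/3}\tau^{8/3}+\tau^4\ll K.
\]
The form $f$ has mass $\gg K^{-\epsilon}$, so dropping the rest of the spectrum gives
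\[
\mathcal J^2=|P_f(A)|^4\lsim GK=K^2/T\lsim K^{4/3}\varrho^{2/3}.
\]
Since $\epsilon$ is arbitrary, Theorem \ref{thm:main} follows. \qed

\begin{proof}[Proof of Corollaries \ref{cor:six} and \ref{cor:two}]
Estimate \eqref{two} is the case $E=[-\tau,\tau]$ of \eqref{main}.

For $W\ge1$, let $E_W$ be the set of $|t|\le K^\theta$ with $|L_f(1/2+it)|>W$. By \eqref{Weyl}, it is empty unless $W\lsim K^{1/3}$. If $|E_W|\ge1$, then \eqref{main} gives $W^2|E_W|\lsim K^{2/3}|E_W|^{2/3}$, that is,
\[
|E_W|\lsim K^2W^{-6}.
\]
If $0<|E_W|<1$, the same bound holds because $W\lsim K^{1/3}$. Taking $W=K^{1/3-\delta}$ bounds the exceptional set, and summing $W^6|E_W|$ over dyadic $W$ gives \eqref{six}.
\end{proof}

\end{document}
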